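\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\eps{\varepsilon}
\newcommand\cl{\mathrm{cl}}
\newcommand\ct{\mathrm{ct}}
\newcommand\Log{\operatorname{Log}}
\newcommand\cO{\mathcal O}
\newcommand\cP{\mathcal P}
\newcommand\cZ{\mathcal Z}
\newcommand\ev[1]{\langle #1\rangle}

\title{Gauss congruence for coloured link invariants\\and the framed LMOV conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The Labastida--Mari\~no--Ooguri--Vafa conjecture predicts that the coloured HOMFLYPT invariants of a link are governed by a family of integers. We prove the framed version of this conjecture for every link, framing and colouring, and strengthen it to closed braids in the solid torus. We also prove the congruence skein relations conjectured by Chen, Liu, Peng and Zhu, and the Hecke lifting conjecture. Our approach is to treat these statements as $q$-Gauss congruences, which can be tested one root of unity at a time.
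\end{abstract}

\section{Introduction}

The \emph{HOMFLYPT invariant} $\ev L$ of a framed oriented link satisfies
\[\ev{L_+}-\ev{L_-}=z\ev{L_0},\qquad z:=q-q^{-1}.\]
It equals $1$ on the empty link, a positive curl multiplies it by $a$, and a disjoint circle multiplies it by $\delta:=(a-a^{-1})/z$. We write $\{m\}:=q^m-q^{-m}$ and $[m]:=\{m\}/z$.

The components of $L$ can be decorated by symmetric functions (see Section \ref{sect:braids}). Suppose there are $r$ components, with framings $w_1,\dots,w_r$. For a tuple of partitions $\lambda=(\lambda^1,\dots,\lambda^r)$, decorating by Schur functions gives the \emph{coloured invariant} $W_\lambda$. Take $r$ alphabets $x=(x_1,\dots,x_r)$, set $s_\lambda(x):=\prod_is_{\lambda^i}(x_i)$, and define $f_\lambda(q,a)$ by
\[\sum_\lambda(-1)^{\sum_iw_i|\lambda^i|}W_\lambda s_\lambda(x)=\exp\Big(\sum_{d\geq1}\frac1d\sum_{\lambda\neq\emptyset}f_\lambda(q^d,a^d)s_\lambda(x^d)\Big).\]
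Finally, let $\sum\hat f_\lambda s_\lambda(x)$ be the result of replacing each power sum $p_m(x_i)$ by $p_m(x_i)/\{m\}$ in $\sum f_\lambda s_\lambda(x)$. Our first result is the \emph{framed LMOV conjecture}.

\begin{theorem}\label{thm:lmov}
For every framed oriented link and every $\lambda\neq\emptyset$,
\[\hat f_\lambda\in z^{-2}\Z[z^2,a^{\pm1}].\]
\end{theorem}

The integer coefficients here are expected to count BPS states. They were predicted in \cite{OV} and \cite{LMV} for zero framing, and by Mari\~no and Vafa in \cite{MV} for arbitrary framing. Liu and Peng in \cite{LP} treat zero framing using the cut-and-join equation. The framed statement is posed as a conjecture in \cite{CLPZ} and \cite{Zhu}. Parts of it were known for the unknot \cite{LuoZhu}, and for one-row colours on links with a quiver description \cite{KRSS,SW}. Mellit in \cite{Mellit} studies the same kind of integrality for operators on symmetric functions, including one which specialises to a change of framing. Our proof uses none of these results.

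Gossow in \cite{Gossow}, building on Gorodetsky \cite{Gorodetsky}, studies sequences satisfying \emph{$q$-Gauss congruence}. Such a congruence is equivalent to a rule for evaluating at roots of unity: at a primitive $d^\text{th}$ root, only the $d$-fold repetitions of smaller objects contribute. Divisibility of integers then follows from divisibility of polynomials. We show that link invariants obey such a rule to second order, with $d$-fold cables as the repetitions.

Let $Z_m(L)$ be $\{m\}^r$ times the invariant of $L$ with every component decorated by the $m^\text{th}$ power sum. It lies in $\Z[z^2,a^{\pm1}]$. Write $\mu$ for the M\"obius function.

\begin{theorem}\label{thm:gauss}
For every knot $K$ with framing $w$ and every $m\geq1$,
\[\sum_{e\mid m}\mu(e)(-1)^{wm/e}Z_{m/e}(K;q^e,a^e)\equiv0\pmod{[m]^2}.\]
\end{theorem}

For prime $m$ this is the \emph{Hecke lifting conjecture}, which was proved for torus knots in \cite{Zhu}. Both theorems come from a pair of local relations. Call a crossing \emph{mixed} if it involves two different components, and a \emph{self-crossing} otherwise. Let $\Phi_d$ be the $d^\text{th}$ cyclotomic polynomial.

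\begin{theorem}\label{thm:skein}
Let $d\geq2$. In $\Z[q^{\pm1},a^{\pm1}]$, every self-crossing satisfies
\[Z_d(L_+)-Z_d(L_-)\equiv(-1)^{d-1}Z_d(L_0)\pmod{\Phi_d(q^2)^2},\]
and every mixed crossing satisfies
\[Z_d(L_+)-Z_d(L_-)\equiv(-1)^{d-1}d\{d\}^2Z_d(L_0)\pmod{z^2\Phi_d(q^2)^4}.\]
\end{theorem}

When $d=p$ is prime, the moduli are $[p]^2$ and $\{p\}^2[p]^2$ up to powers of $q$. These are the \emph{congruence skein relations} conjectured in \cite{CLPZ}, where they are verified for several families of links. Power sums were already known to pass through other strands at roots of unity (see \cite{Morton}, \cite{BW} and \cite{BH}). Theorem \ref{thm:skein} supplies the higher-order terms which integrality requires.

Most of our arguments take place before a closed braid is evaluated in the sphere. As a result we obtain Theorem \ref{thm:annulus}, a stronger form of Theorem \ref{thm:lmov} which concerns all Hecke algebra characters of a cabled braid.

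The longer proofs are collected in Section \ref{sect:proofs}.

\section{Braids}\label{sect:braids}

We fix notation for closed braids and record the standard results that we use.

\subsection{Hecke algebras}

The Hecke algebra of the braid group $B_n$ has relations $\sigma_i-\sigma_i^{-1}=z$ and a basis $(T_w)_{w\in S_n}$ of positive permutation braids. Over $F:=\mathbb C(q)$ it is split semisimple, with simple modules $V_\lambda$ and characters $\chi_\lambda$ for $\lambda\vdash n$. Let $\ct(\lambda)$ be the sum of the contents of the boxes of $\lambda$. The following facts are standard (see \cite{GP} and \cite{Mathas}).
\begin{itemize}
\item The braid $J_i:=\sigma_{i-1}\cdots\sigma_1\sigma_1\cdots\sigma_{i-1}$ acts on the seminormal basis vector of a tableau by $q^{2c}$, where $c$ is the content of the box containing $i$. The full twist $\Delta^2$ acts on $V_\lambda$ by $q^{2\ct(\lambda)}$.
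\item The coefficient $\tau(h)$ of the identity in $h$ is a trace, for which $(T_w)$ and $(T_{w^{-1}})$ are dual bases. We have $\tau=\sum_\lambda\chi_\lambda/D_\lambda$, where
\[D_\lambda=q^{\ct(\lambda)}\prod_{\square\in\lambda}[\mathrm{hook}(\square)].\]
\item The element $\sum_wT_whT_{w^{-1}}$ acts on $V_\lambda$ by the scalar $D_\lambda\chi_\lambda(h)$.
\end{itemize}
Duality of the bases gives the identities
\begin{equation}\label{eq:casimir}
\begin{aligned}
\sum_wT_wh\otimes T_{w^{-1}}&=\sum_wT_w\otimes hT_{w^{-1}},\\
\sum_whT_w\otimes T_{w^{-1}}&=\sum_wT_w\otimes T_{w^{-1}}h.
\end{aligned}
\end{equation}

\subsection{Decorations}

Let $\Lambda$ be the ring of symmetric functions over $F$, with Schur functions $s_\lambda$ and power sums $P_m$. By \cite{Turaev} and \cite{Lukac}, closed braids in the solid torus span a skein algebra isomorphic to $\Lambda$, in which the closure of $h$ is
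\[\cl(h)=\sum_\lambda\chi_\lambda(h)s_\lambda.\]
The kernel of $\cl$ is spanned by commutators, and juxtaposition satisfies $\cl(h\otimes h')=\cl(h)\cl(h')$.

Diagrams carry the blackboard framing. To \emph{decorate} a component by $\cl(h)$, where $h$ has $m$ strands, replace it by $m$ parallel copies and insert $h$ once. This extends linearly to $\Lambda$, and decorating by a product is the same as decorating parallel copies by its factors. We write $\beta(g_1,\dots,g_r)\in\Lambda$ for the closure of a braid $\beta$ with decorations $g_i$, or $\beta(g)$ when they are all equal.

Let $\gamma_k:=\sigma_1\cdots\sigma_{k-1}\in B_k$. The Rosso--Jones formula (see \cite{RJ} and \cite{LinZheng}) states that
\begin{equation}\label{eq:RJ}
\gamma_k(s_\nu)=\sum_\lambda(s_\nu\circ P_k,s_\lambda)\,q^{2\ct(\lambda)/k-2\ct(\nu)}s_\lambda,
\end{equation}
where $\circ$ is plethysm and $(\,,)$ is the Hall inner product. We only apply it to hooks. Recall that $P_m=\sum_j(-1)^js_{(m-j,1^j)}$, that $2\ct(m-j,1^j)=m(m-1-2j)$, and that by the Pieri rule
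\begin{equation}\label{eq:hooks}
(v-v^{-1})\sum_{j=0}^{m-1}(-1)^jv^{m-1-2j}s_{(m-j,1^j)}=[t^m]\exp\Big(\sum_{i\geq1}(v^i-v^{-i})P_i\frac{t^i}{i}\Big).
\end{equation}

\begin{definition}
Set $Y_m:=\{m\}P_m$, $E_m:=P_m/\{m\}$ and $A_k:=z\,\cl(\gamma_k)$, and let
\[\cZ:=\Z[z^2][A_1,A_2,\dots].\]
Let $\psi_d$ be the ring homomorphism with $q\mapsto q^d$, $a\mapsto a^d$, $P_m\mapsto P_{dm}$ and $p_m(x_i)\mapsto p_{dm}(x_i)$. In particular, $\psi_d(Y_m)=Y_{dm}$.
\end{definition}

Taking $\nu=(1)$ in (\ref{eq:RJ}) and $v=q$ in (\ref{eq:hooks}) gives
\begin{equation}\label{eq:AY}
1+\sum_{k\geq1}A_kt^k=\exp\Big(\sum_{m\geq1}Y_m\frac{t^m}m\Big).
\end{equation}
If $\beta$ has $r$ components then $\beta(Y_1)=z^r\cl(\beta)$, so the skein relation reads
\begin{equation}\label{eq:classical}
\beta_+(Y_1)-\beta_-(Y_1)=\begin{cases}\beta_0(Y_1)&\text{at a self-crossing,}\\z^2\beta_0(Y_1)&\text{at a mixed crossing.}\end{cases}
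\end{equation}

\begin{lemma}\label{lem:knots}
Every braid satisfies $\beta(Y_1)\in\cZ$. Moreover, each $Y_k$ is a finite sum $\sum_bn_b\,b(Y_1)$, where $n_b\in\Z$ and each $b\in B_k$ closes to a knot.
\end{lemma}
\begin{proof}
Conjugating, switching crossings and smoothing crossings reduces any braid in finitely many steps to juxtapositions of the $\gamma_k$ (see \cite{Turaev}). The first claim then follows from (\ref{eq:classical}).

By (\ref{eq:AY}) and Newton's identities, $Y_k$ is an integer combination of elements $\beta(Y_1)$ with $\beta\in B_k$. If $\beta$ has several components, choose adjacent strands $i$ and $i+1$ on different ones. Then $\beta(Y_1)=(\sigma_i\beta)(Y_1)-(\sigma_i^{-1}\beta)(Y_1)$, and both new braids have fewer components.
\end{proof}

Evaluation in the sphere is a ring homomorphism on $\Lambda$ with $\ev{A_k}=a^{k-1}(a-a^{-1})$. It therefore sends $\cZ$ into $\Z[z^2,a^{\pm1}]$. By (\ref{eq:AY}) we have $\ev{Y_m}=a^m-a^{-m}$, so it commutes with $\psi_d$. Every framed oriented link is a closed braid, since framings can be adjusted by stabilisation. Hence $Z_m(L)=\ev{L(Y_m)}$ lies in $\Z[z^2,a^{\pm1}]$.

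\section{Congruence skein relations}\label{sect:skein}

We study a crossing of two cables near a fixed root of unity. The main result is Proposition \ref{prop:local}, on which the rest of the paper depends.

\subsection{Setup}

Fix $d\geq2$ and $\zeta\in\mathbb C$ such that $\zeta^2$ is a primitive $d^\text{th}$ root of unity. Let $R\subset F$ be the local ring of functions with no pole at $q=\zeta$. Its maximal ideal is generated by $\eps:=\{d\}$, and $\{m\}$ is a unit when $d\nmid m$. For $m=dk$, we have
\begin{equation}\label{eq:ratio}
\frac{\{dm\}}{\{m\}}=\sum_{j=0}^{d-1}q^{m(d-1-2j)}\equiv(-1)^{(d-1)k}d\pmod{\eps^2}.
\end{equation}
Indeed, $\zeta^d=\pm1$, with the negative sign when $d$ is even, and the sum is an even function of $\log(q/\zeta)$.

From now on $H_n$ denotes the Hecke algebra over $R$. We call the elements of
\[\cO:=R[A_1,A_2,\dots]=R[Y_1,Y_2,\dots]\]
\emph{regular}. By Lemma \ref{lem:knots}, $\cl(H_n)$ is exactly the degree $n$ part of $\cO$. In particular, a braid with regular decorations is regular. We also have $\psi_d(\cZ)\subset\cO$.

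Fix $y\in H_d$ with $\cl(y)=Y_d$, and write $\lambda_j:=(d-j,1^j)$ for $0\leq j<d$. Then $\chi_{\lambda_j}(y)=(-1)^j\eps$, and all other characters vanish on $y$. For a central element $c\in H_d$, let $c_j$ be its eigenvalue on $V_{\lambda_j}$, and let $\bar c$ be the mean of $c_0,\dots,c_{d-1}$.

\begin{lemma}\label{lem:central}
The element $y$ has the following properties.
\begin{itemize}
\item[(a)] There is a central element $\Pi\in H_d$ such that $D_{\lambda_j}=(-1)^j\eps\Pi_j$ and
\[\sum_{w\in S_d}T_wyT_{w^{-1}}=\eps^2\Pi.\]
\item[(b)] If $c\in H_d$ is central, then the $c_j$ lie in $R$ and are congruent modulo $\eps$, and $\cl(cy)\equiv\bar c\,Y_d\pmod{\eps^2\cO}$.
\item[(c)] We have $\cl(\Delta^{\pm2}y)\equiv(-1)^{d-1}Y_d\pmod{\eps^2\cO}$.
\end{itemize}
\end{lemma}

\begin{example}\label{ex:two}
When $d=2$ we can take $y=z(\sigma_1+\sigma_1^{-1})$. Since $(\sigma_1+\sigma_1^{-1})^2=[2]^2$, we find $y+\sigma_1^2y=z[2]^2\sigma_1$. This illustrates both (a) and (c).
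\end{example}

\subsection{Cabled crossings}

Let $k\in\{1,d\}$ and consider the subalgebra $\cP:=H_d\otimes H_k$ of $H_{d+k}$.

\begin{definition}\label{def:sim}
For $h,h'\in H_{d+k}$, write $h\sim h'\pmod{\eps^i}$ if $h-h'$ is the sum of an element of $\eps^iH_{d+k}$ and an $F$-linear combination of commutators $pg-gp$, with $p\in\cP$ and $g\in H_{d+k}$. Define the \emph{norm}
\[N(h):=\sum_{w\in S_d\times S_k}T_whT_{w^{-1}}.\]
\end{definition}

Let $M_j$ be the span of those $T_w$ for which $w$ sends exactly $j$ elements of $\{1,\dots,d\}$ outside this set. Then $H_{d+k}=M_0\oplus\cdots\oplus M_k$ as $\cP$-bimodules. Let $\pi_j$ be the projection onto $M_j$.

The next lemma lets us discard the terms which break a cable apart. It plays the role of the fixed-point condition on Lyndon structures in \cite{Gossow}. The proof is a form of Higman's criterion; for earlier uses of norms in Hecke algebras, see \cite{LJones}.

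\begin{lemma}[Broken cables]\label{lem:broken}
If $N(h)\in\eps^iH_{d+k}$ and $0<j<d$, then $\pi_j(h)\sim0\pmod{\eps^i}$.
\end{lemma}

Now take $k=d$, and let $\omega\in B_{2d}$ be the positive crossing of two $d$-cables. The two remaining summands are $M_0=\cP$ and $M_d=\cP\omega$. We call an element $g$ a \emph{flip} if $g(h\otimes h')=(h'\otimes h)g$ for all $h,h'\in H_d$. For example, $\omega$ and $\omega^{-1}$ are flips.

\begin{lemma}[Whole cables]\label{lem:whole}
For every flip $g\in\cP$ there exists $\rho\in R$ such that
\begin{align*}
(y\otimes1)g&\sim\rho\,(y\otimes y)\pmod{\eps^2},\\
(y\otimes y)g\omega&\sim d\rho\,\eps^2(y\otimes1)\omega\pmod{\eps^4}.
\end{align*}
\end{lemma}

\subsection{Main results}

\begin{proposition}\label{prop:local}
The following relations hold, the first in $H_{d+1}$ and the others in $H_{2d}$:
\begin{align}
(y\otimes1)(J_{d+1}-1)&\sim0\pmod{\eps^2},\label{eq:thin}\\
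(y\otimes1)(\omega-\omega^{-1})&\sim(-1)^{d-1}y\otimes y\pmod{\eps^2},\label{eq:self}\\
(y\otimes y)(\omega^2-1)&\sim(-1)^{d-1}d\,\eps^2(y\otimes1)\omega\pmod{\eps^4}.\label{eq:mixed}
\end{align}
\end{proposition}

These relations can be applied inside any closed braid or link diagram. Suppose two adjacent parallel strands lie on different components $K$ and $K'$. Replace these components by their $d$-cable and $k$-cable, decorate the others in any way, and insert $h\in H_{d+k}$ across the two cables. An element of $\cP$ slides from the top of $h$ along the cables to the bottom of $h$, so the commutators in Definition \ref{def:sim} contribute zero. If $h$ is a braid, the insertion replaces $K\cup K'$ by some undecorated components.

At a self-crossing, the triple $(L_+,L_-,L_0)$ is obtained by inserting $(\sigma,\sigma^{-1},1)$ into $L_0$. At a mixed crossing, it is obtained by inserting $(\sigma^2,1,\sigma)$ into $L_-$. After decorating by $Y_d$, these triples become the three terms of (\ref{eq:self}) and of (\ref{eq:mixed}) respectively. Likewise, (\ref{eq:thin}) describes switching a crossing between a component decorated by $Y_d$ and an undecorated one. Conjugating by the half twist gives the same relation with the two cables in the other order.

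\begin{proof}[Proof of Theorem \ref{thm:skein}]
A link with regular decorations evaluates into $R[a^{\pm1}]$. By (\ref{eq:self}) and (\ref{eq:mixed}), the differences between the two sides vanish to orders $2$ and $4$ respectively at every root $\zeta$ of $\Phi_d(q^2)$.

In the mixed case, expand each $Y_d$ by Lemma \ref{lem:knots}. The resulting satellites of $L_+$ and $L_-$ differ only at mixed crossings, so $z^2$ divides $Z_d(L_+)-Z_d(L_-)$ by the skein relation. It also divides $\{d\}^2$. The moduli are monic up to powers of $q$, so the quotients have integer coefficients.
\end{proof}

Comparing Proposition \ref{prop:local} with (\ref{eq:classical}) determines every braid decorated by $Y_d$ to second order.

\begin{theorem}\label{thm:frobenius}
If $\beta$ has $n$ strands and $r$ components, then
\[\beta(Y_d)\equiv(-1)^{(d-1)(n-r)}\psi_d(\beta(Y_1))\pmod{\eps^2\cO}.\]
\end{theorem}

\section{Connected invariants}\label{sect:connected}

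The logarithm in Theorem \ref{thm:lmov} is a generating function for cumulants. We show that these have at most double poles, however many components are involved, and we compute their polar parts.

\subsection{Definition}

\begin{definition}
Divide the components of a decorated closed braid into \emph{parts} labelled $1,\dots,\ell$. For $S\subseteq\{1,\dots,\ell\}$, let $X_S\in\Lambda$ be obtained by deleting the parts outside $S$. The \emph{connected invariant} is
\[\sum_{\mathcal S}(-1)^{|\mathcal S|-1}(|\mathcal S|-1)!\prod_{S\in\mathcal S}X_S,\]
where $\mathcal S$ ranges over the set partitions of $\{1,\dots,\ell\}$.
\end{definition}

The connected invariant is linear in each decoration, and has two further properties.
\begin{itemize}
\item \emph{Splitting.} If $\ell\geq2$ and one part lies above all the others, the connected invariant is zero. This is the usual vanishing of cumulants, since that part factors out of every $X_S$ containing it.
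\item \emph{Merging.} Switch a crossing between parts $1$ and $2$. Suppose a local relation, such as the skein relation or one from Proposition \ref{prop:local}, expresses the change as a linear combination of insertions. Then the connected invariant changes by the same combination of the connected invariants of these insertions, with parts $1$ and $2$ merged into a single part.
\end{itemize}
To see the second property, note that $X_S$ is unchanged unless $\{1,2\}\subseteq S$, in which case the local relation applies to it. Hence only the partitions with $1$ and $2$ in a common block contribute to the change.

\begin{definition}
Suppose $\beta$ has $\ell$ components, with framings $w_1,\dots,w_\ell$. For a tuple $\mathbf m=(m_1,\dots,m_\ell)$ of positive integers, let $\kappa_{\mathbf m}(\beta)$ be the connected invariant in which the $i^\text{th}$ part is the $i^\text{th}$ component, decorated by $(-1)^{m_iw_i}E_{m_i}$. We write $d\mid\mathbf m$ if $d$ divides every $m_i$.
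\end{definition}

\subsection{Roots of unity}

We keep the notation $d$, $\zeta$ and $\cO$ from Section \ref{sect:skein}.

\begin{lemma}\label{lem:regular}
Suppose each part either is a single component decorated by $E_d$, or has only regular decorations. If at least one part is of the second kind, the connected invariant is regular.
\end{lemma}
\begin{proof}
We induct on the number of parts of the first kind. If there are none, every $X_S$ is regular. Otherwise, by linearity we can assume the parts of the second kind are undecorated. Choose a component decorated by $E_d=Y_d/\eps^2$, and lift it above all the others by switching crossings. The connected invariant is then zero, so it is enough to show that each switch changes it by a regular element.

At a crossing with an undecorated part, divide (\ref{eq:thin}) by $\eps^2$. The change is an $R$-linear combination of connected invariants in which the merged part is undecorated. At a crossing with another $E_d$, divide (\ref{eq:mixed}) by $\eps^4$. The coefficients again lie in $R$, and the merged part is either undecorated or a single component decorated by $E_d$. Every term has fewer parts of the first kind, and still has a part of the second kind.
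\end{proof}

The following is our analogue of the root-of-unity characterisation of $q$-Gauss congruence in \cite{Gorodetsky} and \cite{Gossow}.

\begin{theorem}\label{thm:poles}
For every $\beta$ and $\mathbf m$, we have $z^2\prod_i[m_i]^2\cdot\kappa_{\mathbf m}(\beta)\in\cZ$. Moreover, modulo $\cO$,
\[\kappa_{\mathbf m}(\beta)\equiv\begin{cases}d^{\ell-1}\psi_d(\kappa_{\mathbf m/d}(\beta))&\text{if }d\mid\mathbf m,\\0&\text{otherwise.}\end{cases}\]
\end{theorem}

\section{Integrality}\label{sect:integrality}

We now combine all roots of unity. Fix a braid $\beta$ with $r$ components and framings $w_1,\dots,w_r$. Define $\mathsf Z:=\beta(\Omega_1,\dots,\Omega_r)$, where
\[\Omega_i:=\exp\Big(\sum_{m\geq1}(-1)^{mw_i}E_m\frac{p_m(x_i)}m\Big),\]
and let
\[\Log\mathsf Z:=\sum_{e\geq1}\frac{\mu(e)}e\psi_e(\log\mathsf Z).\]

Let $\nu=(\nu^1,\dots,\nu^r)$ be a tuple of partitions with $\ell\geq1$ rows in total. Take one parallel copy of the $i^\text{th}$ component for each row of $\nu^i$, and let $\kappa_\nu$ be the invariant $\kappa_{\mathbf m}$ of this braid, where $\mathbf m$ lists the row lengths. The exponential formula gives $\log\mathsf Z=\sum_\nu\kappa_\nu p_\nu(x)/\mathfrak z_\nu$, where $\mathfrak z_\nu$ is the product of the centraliser orders of the cycle types $\nu^i$. Since $\mathfrak z_{e\nu}=e^\ell\mathfrak z_\nu$, we obtain
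\begin{equation}\label{eq:G}
\Log\mathsf Z=\sum_\nu G_\nu\frac{p_\nu(x)}{\mathfrak z_\nu},\qquad G_\nu:=\sum_{e\mid\nu}\mu(e)e^{\ell-1}\psi_e(\kappa_{\nu/e}).
\end{equation}

\begin{theorem}\label{thm:annulus}
For every braid, the coefficient of each $s_\lambda(x)$ in $\Log\mathsf Z$ lies in $z^{-2}\cZ$.
\end{theorem}

\begin{proof}[Proof of Theorems \ref{thm:lmov} and \ref{thm:gauss}]
Present the link as a closed braid. The substitution $p_m\mapsto p_m/\{m\}$ commutes with every $\psi_e$, so the Cauchy identity gives $\ev{\Log\mathsf Z}=\sum\hat f_\lambda s_\lambda(x)$. Theorem \ref{thm:lmov} follows since $\ev\cZ\subseteq\Z[z^2,a^{\pm1}]$.

For a knot, the sum in Theorem \ref{thm:gauss} equals $\{m\}^2\ev{G_{(m)}}$. This is divisible by $[m]^2$, because $\ev{G_{(m)}}=\sum_j(-1)^j\hat f_{(m-j,1^j)}$.
\end{proof}

\begin{example}
The braid $\sigma_1\in B_2$ closes to the unknot with framing $1$. Set $\alpha:=a-a^{-1}$. Using Example \ref{ex:two},
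\[\ev{\kappa_{(1)}}=-\frac{a\alpha}{z^2},\qquad\ev{\kappa_{(1,1)}}=\frac{a^3\alpha}{z^2},\qquad\ev{\kappa_{(2)}}=\frac{a^3\alpha}{z^2}-\frac{a^2(a^2-a^{-2})}{\{2\}^2}.\]
The last term is $\psi_2\ev{\kappa_{(1)}}$, so the double pole at $q^2=-1$ cancels in $\ev{G_{(2)}}$. We obtain $\hat f_{(2)}=a^3\alpha/z^2$ and $\hat f_{(1,1)}=0$.
\end{example}

\begin{remark}
Mari\~no in \cite{Marino} conjectures an analogue of Theorem \ref{thm:lmov} for the Kauffman polynomial. We do not treat that conjecture here.
\end{remark}

\section{Proofs}\label{sect:proofs}

\begin{proof}[Proof of Lemma \ref{lem:central}]
(a) Set $\Pi:=z^{-d}\prod_{i=2}^d(J_i-1)$, which lies in $H_d$ since $z$ is a unit. It acts on $V_\lambda$ by the scalar $z^{-1}\prod q^c[c]$, where $c$ runs over the contents of all boxes except the first. Hence $\Pi$ is central, it vanishes unless $\lambda$ is a hook, and
\[\Pi_j=z^{-1}(-1)^jq^{\ct(\lambda_j)}[j]!\,[d-1-j]!=(-1)^jD_{\lambda_j}/\eps.\]
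Both sides of the claimed identity therefore act on every $V_\lambda$ by $D_\lambda\chi_\lambda(y)$.

(b) Each $c_j\in F$ is integral over $R$, so lies in $R$. Set $v_j:=(-1)^js_{\lambda_j}$. Expanding in power sums gives
\begin{equation}\label{eq:v}
v_j=\frac{P_d}d+r_j,\qquad r_j\in\cO,\qquad\sum_jr_j=0,
\end{equation}
since $P_1,\dots,P_{d-1}$ are regular and $\sum_jv_j=P_d$. Choose $h\in H_d$ with $\cl(h)=v_j-v_0$. Then
\[(c_j-c_0)v_0=\cl(ch)-c_j\cl(h)\in\cO.\]
The coefficient of $Y_d$ in $v_0$ is $1/(d\eps)$, so $c_j\equiv c_0\pmod\eps$. Finally,
\[\cl(cy)=\eps\sum_jc_jv_j=\bar c\,Y_d+\eps\sum_j(c_j-\bar c)r_j,\]
and the last term lies in $\eps^2\cO$.

(c) For $c=\Delta^{\pm2}$ we have $c_j=q^{\pm d(d-1-2j)}$. Then $\bar c\equiv(-1)^{d-1}\pmod{\eps^2}$ by (\ref{eq:ratio}).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:broken}]
The summand $M_j$ corresponds to a single double coset of $S_d\times S_k$. By the Mackey decomposition (see \cite[Section 9.1]{GP}), $M_j\cong\cP\otimes_{\mathcal Q}\cP$ for two parabolic embeddings into $\cP$ of
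\[\mathcal Q=H_{d-j}\otimes H_j\otimes H_j\otimes H_{k-j}.\]
Every factor has fewer than $d$ strands. So $\mathcal Q$ is semisimple at $q=\zeta$, and hence separable over $R$. It follows that $M_j$ is a direct summand of the bimodule $M:=\cP\otimes_R\cP$.

The norm is defined on every $\cP$-bimodule and commutes with bimodule maps. It is therefore enough to show that any $\xi\in M$ with $N(\xi)\in\eps^iM$ lies in $\eps^iM$ modulo commutators. Modulo commutators, $\xi$ equals $p\otimes1$ for some $p\in\cP$. The norm kills commutators by (\ref{eq:casimir}), so
\[N(\xi)=\sum_wT_wp\otimes T_{w^{-1}}.\]
The term $w=1$ shows that $p\in\eps^i\cP$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:whole}]
Applying the flip condition to central idempotents shows that $g$ acts by zero on $V_\lambda\otimes V_\nu$ for $\lambda\neq\nu$. By Schur's lemma, it acts on $V_\lambda\otimes V_\lambda$ as a scalar $g_\lambda$ times the exchange of the two factors. The element $(\mathrm{id}\otimes\tau)(g)\in H_d$ then acts on $V_\lambda$ by $g_\lambda/D_\lambda$, so it is central. Let $c$ be its product with $\Pi$. By Lemma \ref{lem:central}(a),
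\[g_{\lambda_j}=(-1)^j\eps c_j.\]
We show that $\rho:=\bar c/d$ has the required properties.

For the first relation, we compute
\[(\cl\otimes\cl)((y\otimes1)g)=\sum_\lambda g_\lambda\chi_\lambda(y)\,s_\lambda\otimes s_\lambda=\eps^2\sum_jc_j\,v_j\otimes v_j.\]
Set $\eta:=\frac1d\sum_j(c_j-\bar c)r_j$, which lies in $\eps\cO$ by Lemma \ref{lem:central}(b). By (\ref{eq:v}),
\[\sum_jc_j\,v_j\otimes v_j=\rho\,P_d\otimes P_d+P_d\otimes\eta+\eta\otimes P_d+\sum_jc_j\,r_j\otimes r_j.\]
Since $\eps P_d$ is regular, the last three terms lie in $(\cl\otimes\cl)(\cP)$. The kernel of $\cl\otimes\cl$ over $F$ is spanned by commutators, so the first relation follows.

For the second, moving either tensor factor around $\omega$ shows that $(h\otimes h')\omega$, $(hh'\otimes1)\omega$ and $(h'h\otimes1)\omega$ agree modulo commutators with $\cP$. Hence, for $p\in\cP$, the class of $p\omega$ depends only on $\cl(\mathrm{mult}(p))$, where $\mathrm{mult}(h\otimes h'):=hh'$. The value $\chi_\lambda(\mathrm{mult}(p))$ is the trace on $V_\lambda\otimes V_\lambda$ of $p$ composed with the exchange. For $p=(y\otimes y)g$, this gives
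\[\cl(\mathrm{mult}(p))=\sum_\lambda g_\lambda\chi_\lambda(y)^2s_\lambda=\eps^3\sum_jc_jv_j=\eps^2\cl(cy).\]
By Lemma \ref{lem:central}(b), this is congruent to $d\rho\,\eps^2\cl(y)$ modulo $\eps^4\cl(H_d)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
The element $J_{d+1}-1=z\sum_{i\leq d}T_{(i,d+1)}$ lies in $M_1$ and commutes with $H_d\otimes1$. The left-hand side of (\ref{eq:thin}) therefore lies in $M_1$ and has norm $\eps^2(\Pi\otimes1)(J_{d+1}-1)$. Now (\ref{eq:thin}) follows from Lemma \ref{lem:broken}.

For the other relations we need two values of $\tau$. This trace factors through a ring homomorphism on $\Lambda$, which sends $A_1$ to $z$ and every other $A_k$ to $0$. By (\ref{eq:AY}),
\[\tau(y)=-(-z)^d,\]
which is a unit in $R$. Next, for $h\in H_n$ the value $\delta^{-n}\ev{\cl(h)}$ is the Markov trace with parameter $a/\delta$ (see \cite{VJones}), so it specialises to $\tau(h)$ at $a=0$. The closure of $(y\otimes1)\omega^{-1}$ is a cabled negative curl, and evaluates to $a^{-d}\ev{\cl(\Delta^{-2}y)}$. Since $a\delta$ specialises to $-1/z$, Lemma \ref{lem:central}(c) gives
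\begin{equation}\label{eq:curl}
-\tau((y\otimes1)\omega^{-1})=-(-z)^d\tau(\Delta^{-2}y)\equiv(-1)^{d-1}\tau(y)^2\pmod{\eps^2}.
\end{equation}

We prove (\ref{eq:self}). Let $\xi$ be its left-hand side. By (\ref{eq:casimir}) and Lemma \ref{lem:central}(a),
\begin{align*}
N(\xi)&=\sum_{u,v\in S_d}(T_uyT_{v^{-1}}\otimes T_vT_{u^{-1}})(\omega-\omega^{-1})\\
&=\sum_{u,v\in S_d}(T_uyT_{u^{-1}}T_{v^{-1}}\otimes T_v)(\omega-\omega^{-1})\in\eps^2H_{2d}.
\end{align*}
So $\xi\sim\pi_0(\xi)+\pi_d(\xi)\pmod{\eps^2}$ by Lemma \ref{lem:broken}. We have $\omega=T_w$, where $w$ is an involution and is the shortest element of its double coset. Since $\omega^{-1}-\omega$ is a combination of shorter basis elements, $\pi_d(\xi)=0$.

Also, $\pi_0(\xi)=(y\otimes1)g$ for the flip $g:=-\pi_0(\omega^{-1})$. By Lemma \ref{lem:whole}, $\xi\sim\rho\,(y\otimes y)\pmod{\eps^2}$ for some $\rho\in R$. Applying $\tau$ and using (\ref{eq:curl}) gives $\rho\equiv(-1)^{d-1}\pmod{\eps^2}$.

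We prove (\ref{eq:mixed}). Now let $\xi$ be its left-hand side. Since $\omega^2$ commutes with $\cP$,
\[N(\xi)=\eps^4(\Pi\otimes\Pi)(\omega^2-1),\]
so $\xi\sim\pi_0(\xi)+\pi_d(\xi)\pmod{\eps^4}$. For $u\in S_d\times S_d$, the value $\tau(\omega^2T_u)=\tau(T_wT_{wu})$ is $1$ if $u$ is the identity and $0$ otherwise. Hence $\pi_0(\omega^2)=1$ and $\pi_0(\xi)=0$.

Write $\pi_d(\omega^2)=g'\omega$ with $g'\in\cP$. This element commutes with $\cP$, so $g'$ is a flip. Let $\rho'$ be its constant from Lemma \ref{lem:whole}. Then
\[\xi\sim d\rho'\eps^2(y\otimes1)\omega\pmod{\eps^4},\]
and it remains to find $\rho'$ modulo $\eps^2$. We have $\tau(M_jM_d)=0$ for $j\neq d$, so
\[\tau(\omega^3(y\otimes1))=\tau(g'\omega^2(y\otimes1))=\tau(g'(y\otimes1))\equiv\rho'\tau(y)^2\pmod{\eps^2}.\]
On the other hand, multiplication by $\omega^2$ preserves the relation $\sim$. Multiplying (\ref{eq:self}) by $\omega^2$ and applying $\tau$ shows that the same trace is congruent to $(-1)^{d-1}\tau(y)^2$. Hence $\rho'\equiv(-1)^{d-1}\pmod{\eps^2}$.
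\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:frobenius}]
We first take $\beta=\gamma_k$. Apply (\ref{eq:RJ}), and then (\ref{eq:hooks}) with $v=q^d$:
\begin{align*}
\gamma_k(\cl(\Delta^2y))&=\eps\sum_{j=0}^{dk-1}(-1)^jq^{d(dk-1-2j)}s_{(dk-j,1^j)}\\
&=[t^{dk}]\exp\Big(\sum_{m\geq1}\frac{\{dm\}}{\{m\}}Y_m\frac{t^m}m\Big).
\end{align*}
If $d\nmid m$ then $\{dm\}/\{m\}\in\eps R$. A monomial of degree $dk$ contains either no factors $Y_m$ with $d\nmid m$, or at least two. So these factors can be dropped modulo $\eps^2\cO$. By (\ref{eq:ratio}) and (\ref{eq:AY}), what remains is congruent to
\[(-1)^{(d-1)k}[t^k]\exp\Big(\sum_{i\geq1}Y_{di}\frac{t^i}i\Big)=(-1)^{(d-1)k}\psi_d(A_k).\]
By Lemma \ref{lem:central}(c), this proves the theorem for $\gamma_k$. It follows by multiplication for juxtapositions of these braids.

For the general case, fix $n$ and define
\[\Gamma(\beta):=(-1)^{(d-1)(n-r)}\beta(Y_d)-\psi_d(\beta(Y_1))\in\cO/\eps^2\cO.\]
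Compare (\ref{eq:self}) and (\ref{eq:mixed}) with (\ref{eq:classical}), noting that $\psi_d(z^2)=\eps^2$. We find that $\Gamma(\beta_+)-\Gamma(\beta_-)$ is zero at a mixed crossing, and equals $\Gamma(\beta_0)$ at a self-crossing. In the latter case $\beta_0$ has $r+1$ components.

We use downward induction on $r\leq n$. By the inductive hypothesis, $\Gamma$ is unchanged by every crossing switch on braids with $r$ components. It is also invariant under conjugation, so it depends only on the cycle type of the underlying permutation. Every cycle type is represented by a juxtaposition of braids $\gamma_k$, where $\Gamma$ vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poles}]
Suppose $\beta$ has $n$ strands and $\ell$ components. Let $C_m(\beta)$ be the connected invariant in which every component is its own part and is decorated by $E_m$. We claim that
\begin{equation}\label{eq:C}
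z^2C_1(\beta)\in\cZ,\qquad C_d(\beta)\equiv(-1)^{(d-1)(n-\ell)}d^{\ell-1}\psi_d(C_1(\beta))\pmod\cO.
\end{equation}
For $\ell=1$, these follow from Lemma \ref{lem:knots} and from Theorem \ref{thm:frobenius} divided by $\eps^2$. For $\ell\geq2$, merging at a mixed crossing gives
\begin{align*}
C_1(\beta_+)-C_1(\beta_-)&=C_1(\beta_0),\\
C_d(\beta_+)-C_d(\beta_-)&\equiv(-1)^{d-1}d\,C_d(\beta_0)\pmod\cO.
\end{align*}
The second line comes from (\ref{eq:mixed}) divided by $\eps^4$. Its error terms have an undecorated part, so they are regular by Lemma \ref{lem:regular}. Since $\beta_0$ has $\ell-1$ components, induction shows that (\ref{eq:C}) holds for $\beta_+$ if and only if it holds for $\beta_-$. We can therefore lift one component above the others, after which $C_1$ and $C_d$ both vanish. This proves (\ref{eq:C}).

Now write $Y_k=\sum_bn_b\,b(Y_1)$ as in Lemma \ref{lem:knots}. Dividing by $\{k\}^2$ gives
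\begin{equation}\label{eq:Ek}
E_k=[k]^{-2}\sum_bn_b\,b(E_1).
\end{equation}
Alternatively, apply $\psi_d$, use Theorem \ref{thm:frobenius}, and divide by $\{dk\}^2=\eps^2\psi_d([k])^2$. Since $\psi_d([k])$ is a unit in $R$, we obtain
\begin{equation}\label{eq:Edk}
E_{dk}\equiv(-1)^{(d-1)(k-1)}\psi_d([k])^{-2}\sum_bn_b\,b(E_d)\pmod\cO.
\end{equation}
Decorating a component by $b(E_m)$ is the same as decorating its satellite with pattern $b$ by $E_m$, and this satellite is again a single component. So the first statement of the theorem follows from (\ref{eq:Ek}) and (\ref{eq:C}).

For the second statement, substitute (\ref{eq:Edk}) for every $E_{m_i}$ with $d\mid m_i$. The other $E_{m_i}$ are regular. By Lemma \ref{lem:regular}, we can discard every term having a regular decoration. If $d\nmid\mathbf m$, no terms remain.

If $m_i=dk_i$ for every $i$, apply (\ref{eq:C}) to each remaining term and then recombine using (\ref{eq:Ek}). This gives $d^{\ell-1}\psi_d(\kappa_{\mathbf m/d}(\beta))$ once the signs are checked. If the $i^\text{th}$ component has $n_i$ strands then $w_i\equiv n_i-1\pmod2$, and its satellites have $k_in_i$ strands. It therefore contributes the sign
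\[(-1)^{dk_iw_i}(-1)^{(d-1)(k_i-1)}(-1)^{(d-1)(k_in_i-1)}=(-1)^{k_iw_i},\]
which is its sign in $\kappa_{\mathbf m/d}(\beta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:annulus}]
Expand $z^2G_\nu$ in monomials in the $A_k$. By the first statement of Theorem \ref{thm:poles}, each coefficient is an element of $\Q[z^2]$ divided by a product of factors $[m]^2\in\Z[z^2]$. Its only possible poles in $\mathbb C^\times$ are thus at points $\zeta$ where $\zeta^2$ has finite order $d\geq2$. We show that $G_\nu$ is regular at each of them.

For $e\mid\nu$, the square of $\zeta^e$ has order $d':=d/\gcd(d,e)$, and $d'\mid\nu/e$ if and only if $d\mid\nu$. The map $\psi_e$ sends elements regular at $\zeta^e$ to elements regular at $\zeta$. If $d\nmid\nu$, then Theorem \ref{thm:poles} at $\zeta^e$ shows that every term of $G_\nu$ is regular.

If $d\mid\nu$, set $e':=ed'=\mathrm{lcm}(d,e)$. The same theorem gives
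\[e^{\ell-1}\psi_e(\kappa_{\nu/e})\equiv(e')^{\ell-1}\psi_{e'}(\kappa_{\nu/e'})\pmod\cO,\]
which is trivially true when $d'=1$. Choose a prime $p\mid d$, and pair each squarefree $e\mid\nu$ coprime to $p$ with $pe$. The two members of a pair have the same $e'$ and opposite M\"obius values, so their terms in (\ref{eq:G}) cancel modulo $\cO$.

A rational function of $z^2$ with no pole at any $q\in\mathbb C^\times$ is a polynomial in $z^2$. Hence the coefficients of $z^2\Log\mathsf Z$ in the basis $A_{k_1}A_{k_2}\cdots s_\lambda(x)$ lie in $\Q[z^2]$.

It remains to prove that these coefficients lie in $\Z((q))$, since $\Q[z^2]\cap\Z((q))=\Z[z^2]$. By (\ref{eq:AY}), we can regard $A_k$ and $Y_m$ as the complete symmetric functions and power sums of a new alphabet $u$. Then $\psi_e$ raises $q$ and every variable of $u$ and $x$ to the $e^\text{th}$ power.

We claim that $\mathsf Z$ is a power series in $u$ and $x$ over $\Z((q))$. Every $\{m\}$ is a unit in this ring. Each $s_\lambda\in\Lambda$ is an integer polynomial in the elements
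\[s_{(k)}=\frac{1}{D_{(k)}}\sum_{w\in S_k}q^{\mathrm{length}(w)}\cl(T_w),\]
so Lemma \ref{lem:knots} shows that $\beta(s_{\lambda^1},\dots,s_{\lambda^r})$ is a polynomial in the $A_k$ over $\Z((q))$. By the Cauchy identity, the coefficient of $s_\lambda$ in $\Omega_i$ is, up to sign, the conjugate Schur function of the alphabet $(q+q^3+q^5+\cdots)x_i$. This proves the claim.

Since $\mathsf Z$ has constant term $1$, it factors degree by degree as
\[\mathsf Z=\prod_M(1-M)^{-b_M},\]
where $M$ ranges over monomials in $q^{\pm1}$, $u$ and $x$ of positive degree in $x$, and every $b_M$ is an integer. Then $\Log\mathsf Z=\sum_Mb_MM$ has coefficients in $\Z((q))$. Products of complete symmetric functions form a $\Z$-basis of the symmetric functions, as do Schur functions, so the same holds in our basis.
\end{proof}

\end{document}
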